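\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Termination of flips and fibers of Calabi--Yau type]
{Termination of flips for fibrations with fibers of Calabi--Yau type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PsAut}{\operatorname{PsAut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cla}{Claim}

\theoremstyle{definition}
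\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{topic}{}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that arbitrary sequences of flips terminate in the following
situations, in every dimension.

(a) Klt pairs over a projective base, when the geometric generic fiber
is of Calabi--Yau type and is a surface, a uniruled threefold, or a
rationally connected variety.

(b) Irregular klt pairs with such Albanese fibers, and klt pairs whose
anti-log canonical divisor is semi-ample.

In (a), neither bigness nor pseudo-effectivity is required, and the
degenerate fibers are arbitrary. The main step is a uniform lower bound
for local volumes. We use Landi's theorem on minimal log discrepancies
and Xu's theorem on the cone conjecture. Where rationally connected
varieties of dimension at least four occur, we also use the existence
of good minimal models, of which a proof has recently been announced.
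\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

The termination conjecture predicts that a klt pair admits no infinite
sequence of flips. It is classical in dimension three, and a proof in
dimension four is given in \cite{oai-four}; see also \cite{mrc} for
uniruled pairs. In arbitrary dimension, Hashizume \cite{hashizume}
proved it for klt pairs with big boundary, after the work of
Han--Qi--Zhuang \cite{hqz} and Han--Liu--Zhuang \cite{hlz}. We do not
prove the full conjecture. We establish it, in every dimension, for
some classes of pairs for which no bigness or pseudo-effectivity is
available.

We write $(\mathrm G_d)$ for the following statement.
\begin{itemize}
\item[$(\mathrm G_d)$] Every projective log canonical pair of dimension
at most $d$, with real boundary and pseudo-effective log canonical
divisor, has a good minimal model.
\end{itemize}
This is classical for $d\leq 3$, and a proof for all $d$ is given in the
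preprint \cite{oai-ab}. We indicate each use of it with $d\geq 4$.

\begin{topic}[\textbf{Termination over a base}]
A normal projective variety $F$ is {\em of Calabi--Yau type} if
$K_F+B\sim_\Q 0$ for some klt pair $(F,B)$. Section \ref{sec3} is
devoted to the next theorem.

\begin{thm}[Termination for fibers of Calabi--Yau type]\label{main}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair, and let
$\pi:X\to S$ be a surjective morphism with connected fibers onto a
normal projective variety. Assume that the geometric generic fiber $F$
of $\pi$ is of Calabi--Yau type and satisfies one of the following
conditions.
\begin{itemize}
\item[(i)] $\dim F\leq 2$.
\item[(ii)] $F$ is a uniruled threefold.
\item[(iii)] $F$ is rationally connected and $(\mathrm G_{\dim F})$ holds.
\end{itemize}
Then every $(K_X+\Delta)$-minimal model program over $S$ terminates.
\end{thm}

The boundary $\Delta$ need not be related to a Calabi--Yau boundary on
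$F$, and $X$ need not be of Calabi--Yau type over $S$. In fact, we
prove termination whenever a suitable cover of $F$ satisfies the
Morrison--Kawamata cone conjecture and abundance (see Theorem
\ref{general}). For rationally connected varieties the cone conjecture
is a theorem of F.~Xu \cite{xu}, under $(\mathrm G_{\dim F})$.

By Shokurov's argument \cite{shokurov} and Landi's theorem on the lower
semicontinuity of minimal log discrepancies \cite{landi}, it is enough
to bound the Cartier index along a sequence of flips. If $S$ is a point,
such a bound follows at once from the cone conjecture, since only
finitely many varieties occur up to isomorphism. For Calabi--Yau
fibrations there are similar finiteness theorems (see \cite{li}). They
do not apply to an arbitrary $X\to S$, because the birational
automorphisms of $F$ may contract components of degenerate fibers.

As in \cite{hqz}, we obtain the bound on the index from a lower bound
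for local volumes (Theorem \ref{volume}). In \cite{hqz}, this lower
bound comes from bigness. Here it comes from two other facts. The
birational automorphisms in question change log discrepancies only by a
bounded factor (Proposition \ref{model}). Moreover, a divisor of bounded
degree along a fibration can be approximated, at any finite set of
valuations, by a divisor from the base (Lemma \ref{descent}). The second
fact lets us treat polarizations which approach the boundary of the big
cone of $F$.
\end{topic}

\begin{topic}[\textbf{Irregular varieties and pairs of Calabi--Yau type}]
Section \ref{sec4} contains two theorems on the absolute minimal model
program. The first one follows from Theorem \ref{main} and the Albanese
morphism.

\begin{thm}[Termination for irregular varieties]\label{irregular}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair, and let
$X\to S$ be the Stein factorization of its Albanese morphism. Assume
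that the geometric generic fiber of $X\to S$ satisfies the hypotheses of
{\em Theorem \ref{main}}. Then every $(K_X+\Delta)$-minimal model
program terminates.
\end{thm}

The second one is a more direct consequence of \cite{xu}, \cite{landi},
and the decomposition theorem of Matsumura--Wang \cite{mw}. It does not
assume rational connectedness.

\begin{thm}[Termination for pairs of Calabi--Yau type]\label{cytype}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair, and assume
$(\mathrm G_{\dim X})$. Suppose that there is a klt pair $(X,B)$ with
$B\geq\Delta$ and $K_X+B\sim_\Q 0$. This holds, for example, if
$-(K_X+\Delta)$ is semi-ample. Then every $(K_X+\Delta)$-minimal model
program terminates.
\end{thm}
\end{topic}

The ground field is $\C$, and all boundaries have rational coefficients.
An algebraic closure of $\C(S)$ is isomorphic to $\C$ as an abstract
field, so results over $\C$ apply to geometric generic fibers. Our
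terminology follows \cite{km}. The extremal rays in a minimal model
program are chosen arbitrarily.

\section{Preliminaries}\label{sec2}

We fix notation and state the results that we quote.

\begin{defn}[Valuations and log discrepancies]
A {\em valuation} on a variety means $u=c\ord_E$, where
$c\in\Q_{>0}$ and $E$ is a prime divisor over the variety. This class is
preserved by restriction and extension in finite extensions of function
fields. For a $\Q$-Cartier divisor $D$, we write $u(D)$ for $c$ times the
coefficient of $E$ in the pull-back of $D$. The {\em log discrepancy} is
$$
A_{X,\Delta}(u)=c\,(1+a(E,X,\Delta)).
$$
We write $A_X$ if $\Delta=0$. We allow $\Delta$ to be non-effective here,
and say that $(X,\Delta)$ is {\em sub-klt} if $A_{X,\Delta}>0$.

For a scheme point $\xi\in X$, we denote by $\mld_\xi(X,\Delta)$ the
infimum of $A_{X,\Delta}(\ord_E)$ over the divisors $E$ with center
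$\overline{\{\xi\}}$. We put $\dim\xi=\dim\overline{\{\xi\}}$.
\end{defn}

\begin{lem}\label{basic}
Let $Y$ be a smooth projective $n$-fold, and let $H$ be a very ample
divisor on $Y$.
\begin{itemize}
\item[(1)] For every effective $\Q$-divisor $G$ and every valuation $u$,
$$u(G)\leq (G\cdot H^{n-1})A_Y(u).$$
\item[(2)] Let $(X,\Delta)$ be a projective sub-klt pair such that
$\C(Y)$ is a finite extension of $\C(X)$. There is $C>0$ such that, for
every $u$,
$$
C^{-1}A_Y(u)\leq A_{X,\Delta}(u|_{\C(X)})\leq CA_Y(u).
$$
\item[(3)] Let $\partial$ be a $\C$-derivation of $\C(Y)$. There is $C>0$
such that $u(\partial f)\geq u(f)-CA_Y(u)$ for every $u$ and every
$f\in\C(Y)$.
\end{itemize}
\end{lem}

\begin{proof}
The multiplicity of $G$ at any point is at most $G\cdot H^{n-1}$, and a
divisor of multiplicity at most one is log canonical. This gives (1).

By the ramification formula, the middle term in (2) is $A_{W,\Theta}(u)$
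for a log smooth sub-klt pair $(W,\Theta)$ which is projective and
birational over $Y$. If the coefficients of $\Theta$ lie in
$[-b,1-\varepsilon]$, where $b\geq 0$ and $0<\varepsilon\leq 1$, then
$\varepsilon A_W\leq A_{W,\Theta}\leq (1+b)A_W$. For a suitable $W$, the
same applies to $A_Y$. This gives (2).

For (3), let $u=\ord_E$ and take \'etale coordinates $y_1,\dots,y_n$ near
the generic point of the center of $E$. The form
$dy_1\wedge\dots\wedge dy_n$ has order $A_Y(u)-1$ along $E$, and
$df\wedge dy_2\wedge\dots\wedge dy_n$ has order at least $u(f)-1$. Hence
$u(\partial f/\partial y_1)\geq u(f)-A_Y(u)$, and likewise for the other
coordinates. The poles of $\partial$ are bounded by a fixed effective
divisor, to which we apply (1).
\end{proof}

\begin{defn}[Local volume]
Let $x$ be a closed point of an $n$-dimensional klt pair $(X,\Delta)$.
For a valuation $v$ with center $x$, put
$\mathfrak a_{>t}(v)=\{f\in\mathcal O_{X,x}\mid v(f)>t\}$ and
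$$
\vol(v)=\limsup_{t\to\infty}\frac{n!}{t^n}
\length\bigl(\mathcal O_{X,x}/\mathfrak a_{>t}(v)\bigr).
$$
The {\em local volume} $\hvol(x,X,\Delta)$ is the infimum of
$A_{X,\Delta}(v)^n\vol(v)$ over these $v$. By \cite{lixu}, this agrees
with the usual definition, in which all real valuations are allowed.
\end{defn}

\begin{thm}[{\cite[Corollary 1.4]{xz}}]\label{index}
The Cartier index at $x$ of any $\Q$-Cartier Weil divisor is at most
$n^n/\hvol(x,X,\Delta)$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{landi}}]\label{lsc}
For a klt pair $(X,\Delta)$, the function $x\mapsto\mld_x(X,\Delta)$ is
lower semicontinuous on the set of closed points. In particular, it is
bounded by $\dim X$.
\end{thm}

The next lemma is a form of the main argument of \cite{shokurov}. We
include the proof of the version we need.

\begin{lem}\label{shok}
Let $(X_0,\Delta_0)\dashrightarrow(X_1,\Delta_1)\dashrightarrow\cdots$ be
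a sequence of flips of projective klt pairs. If there is an integer
$r>0$ such that $r(K_{X_i}+\Delta_i)$ is Cartier for every $i$, then the
sequence is finite.
\end{lem}

\begin{proof}
Suppose that it is infinite. Let $E_i\subset X_i$ and
$E_i^+\subset X_{i+1}$ be the flipping and flipped loci, and let $a_i$ be
the minimum of $\mld_\xi(X_i,\Delta_i)$ over $\xi\in E_i$. By Theorem
\ref{lsc}, $a_i$ lies in the finite set
$\frac1r\mathbb Z\cap(0,\dim X_0]$. Put $a=\liminf a_i$. After truncating
the sequence, $a_i\geq a$ for all $i$. There is $d$ such that, for
infinitely many $i$, some $d$-dimensional point of $E_i$ has minimal log
discrepancy $a$.

Let $W_i\subset X_i$ be the closure of the set of $d$-dimensional points
$\xi$ with $\mld_\xi\leq a$. For any $\xi$ and a general closed point $x$
of $\overline{\{\xi\}}$, we have $\mld_x=\mld_\xi+\dim\xi$ (see
\cite[Section 2]{ambro}). By Theorem \ref{lsc}, it follows that
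$\mld_x\leq a+d$ at every closed point of $W_i$. Hence $\mld_\xi\leq a$ at
every $d$-dimensional point of $W_i$.

Every point of $E_i^+$ has minimal log discrepancy greater than $a$ by
\cite[Lemma 3.38]{km}. Thus $\dim(W_{i+1}\cap E_i^+)<d$. The flip
identifies $W_i\setminus E_i$ with $W_{i+1}\setminus E_i^+$. Let $b(W)$ be
the dimension of the subspace of $H^{BM}_{2d}(W,\Q)$ spanned by algebraic
cycles. The localization sequence for Borel--Moore homology gives
$$
b(W_{i+1})=b(W_{i+1}\setminus E_i^+)=b(W_i\setminus E_i)\leq b(W_i).
$$
The inequality is strict if $W_i\cap E_i$ contains a $d$-dimensional
subvariety, since its class in the projective scheme $W_i$ is non-zero.
This happens infinitely often, a contradiction.
\end{proof}

\begin{defn}[Cone conjecture]\label{cone}
A {\em Calabi--Yau pair} is a projective klt pair $(F,B)$ with
$K_F+B\sim_\Q 0$. Let $F$ be $\Q$-factorial. A {\em small modification}
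of $F$ is a birational map to a projective $\Q$-factorial variety which
is an isomorphism in codimension one. Let $\PsAut(F,B)$ be the group of
small modifications $F\dashrightarrow F$ which preserve $B$.

Let $\mathcal A^e(F)$ and $\mathcal M^e(F)$ be the intersections of the
effective cone with the nef cone and with the closed movable cone. The
{\em cone conjecture} (see \cite{totaro}) includes the following
assertions.
\begin{itemize}
\item[(1)] $\mathcal A^e(F)$ is the union of the $\Aut(F,B)$-translates of
a rational polyhedral cone.
\item[(2)] $\mathcal M^e(F)$ is the union of the $\PsAut(F,B)$-translates
of a rational polyhedral cone, and $F$ has finitely many small
modifications up to $\PsAut(F,B)$.
\end{itemize}
We call $(F,B)$ {\em polyhedral} if, on each of its small modifications,
(1) and (2) hold and every nef effective $\Q$-divisor is semi-ample.
\end{defn}

\begin{thm}\label{known}
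A $\Q$-factorial Calabi--Yau pair $(F,B)$ is polyhedral in each of the
following cases.
\begin{itemize}
\item[(1)] $\dim F\leq 2$ {\em (\cite{totaro})}.
\item[(2)] $F$ is an abelian variety {\em (\cite{ps})}.
\item[(3)] $F$ is rationally connected and $(\mathrm G_{\dim F})$ holds
{\em (\cite[Theorem 1.3]{xu})}.
\end{itemize}
\end{thm}

Here the semi-ampleness of a nef effective $D$ is classical in case (2).
In the other cases it is abundance for $(F,B+\varepsilon D)$.

\begin{thm}[{\cite[Theorem 1.3]{mw}}]\label{decomp}
A Calabi--Yau pair has a finite cover, \'etale in codimension one, of the
form
$$
(R,B_R)\times F_0\times Z_1\times\dots\times Z_s.
$$
Here $R$ is rationally connected, $F_0$ is an abelian variety, and the
$Z_l$ are klt with $K_{Z_l}\sim_\Q 0$ and
$h^1(Z_l,\mathcal O_{Z_l})=0$. The boundary of the cover is the pull-back
of $B_R$.
\end{thm}

\begin{defn}[Admissible varieties]\label{adm}
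A normal projective variety $F$ is {\em admissible} if there are
polyhedral Calabi--Yau pairs $(F_l,B_l)$ with $h^1(F_l,\mathcal O_{F_l})=0$
for $1\leq l\leq s$, an abelian variety $F_0$, and a dominant generically
finite rational map
$$
F^\natural:=F_0\times F_1\times\dots\times F_s\dashrightarrow F
$$
with the following property. Every prime divisor on the normalization of
$F$ in the function field of $F^\natural$ appears as a divisor on
$F^\natural$. We allow $s=0$ and $\dim F_0=0$.
\end{defn}

If $F$ is admissible and $F\dashrightarrow F'$ is a birational map whose
inverse contracts no divisor, then $F'$ is admissible, with the same
$F^\natural$.

\section{Termination over a base}\label{sec3}

Throughout this section, $(X,\Delta)$ is a projective $\Q$-factorial klt
pair of dimension $n$, and $\pi:X\to S$ is a surjective morphism with
connected fibers onto a normal projective variety. Its geometric generic
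fiber is denoted by $F$. We write $\pi$ for the structure morphism of
any variety over $S$. The words {\em horizontal} and {\em vertical} refer
to $S$. Our goal is the following estimate.

\begin{thm}[Lower bound for local volumes]\label{volume}
Assume that $F$ is admissible. Then there is $\varepsilon>0$ with the
following property. Let $X\dashrightarrow X'$ be a small modification
over $S$, let $\Delta'$ be the strict transform of $\Delta$, and assume
that $A_{X',\Delta'}\geq A_{X,\Delta}$. Then
$\hvol(x,X',\Delta')\geq\varepsilon$ for every closed point $x\in X'$.
\end{thm}

We begin with two lemmas. The first one combines the standard
approximation of a divisor by its multiplier ideal (see \cite{del}) with
a Wronskian argument.

\begin{lem}\label{descent}
Let $\rho:Y\to T$ be a surjective morphism with connected fibers between
smooth projective varieties, and let $\mathcal B\subset N^1(Y)_\R$ be a
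bounded set. Then there are $C>0$ and a bounded set
$\mathcal B'\subset N^1(T)_\R$ with the following property.

Let $G$ be an effective $\Q$-divisor on $Y$ such that
$[G]-\rho^*\xi\in\mathcal B$ for some $\xi\in N^1(T)_\R$, and let
$\mathcal U$ be a finite set of valuations on $Y$. Then there is an
effective divisor $G_T$ on $T$ such that $[G_T]-\xi\in\mathcal B'$ and
$$
|u(G)-u(\rho^*G_T)|\leq CA_Y(u)\qquad\text{for every }u\in\mathcal U.
$$
\end{lem}

\begin{proof}
Choose a Cartier divisor $M$ on $T$ such that $[M]-\xi$ lies in a fixed
bounded fundamental domain of the lattice $N^1(T)$. Then $[\rho^*M-G]$
lies in a fixed bounded set. By Nadel vanishing and
Castelnuovo--Mumford regularity \cite[Proposition 9.4.26]{laz}, there is
a Cartier divisor $H$ on $Y$, independent of $G$ and $\xi$, such that
$\mathcal O_Y(H+\rho^*M)\otimes\mathcal J(G)$ is globally generated. For
every valuation $u$,
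$$
u(G)-A_Y(u)\leq u(\mathcal J(G))\leq u(G).
$$
The first inequality follows from the definition of the multiplier ideal
$\mathcal J(G)$. The second follows from subadditivity \cite{del}, which
gives $\mathcal O_Y(-kG)=\mathcal J(kG)\subset\mathcal J(G)^k$ when $kG$ is
integral.

Take a general section of the above sheaf and regard it as a rational
function $s$. Then $u(\ddiv s+H+\rho^*M)=u(\mathcal J(G))$ for
$u\in\mathcal U$. Therefore,
\begin{equation}\label{eq-s}
|u(s)+u(H)+u(\rho^*M)-u(G)|\leq A_Y(u)\qquad(u\in\mathcal U).
\end{equation}

Fix a $\C(T)$-basis $e_1,\dots,e_r\in\C(Y)$ of the generic stalk of
$\rho_*\mathcal O_Y(H)$, and fix a divisor $H_T$ on $T$ with
$\rho_*\mathcal O_Y(H)\subset\bigoplus_\alpha\mathcal O_T(H_T)e_\alpha$.
We can write
$$
s=\sum_\alpha c_\alpha e_\alpha,\qquad
c_\alpha\in H^0(T,\mathcal O_T(M+H_T))\subset\C(T).
$$
Let $c$ be a general $\C$-linear combination of the $c_\alpha$. Then
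$u(c)=\min_\alpha u(c_\alpha)$ for $u\in\mathcal U$. The divisor
$G_T=\ddiv c+M+H_T$ is effective, and $[G_T]-\xi$ is bounded. By
\eqref{eq-s} and Lemma \ref{basic} (1), it remains to show that
$|u(s)-u(c)|\leq CA_Y(u)$ for $u\in\mathcal U$.

Since the $e_\alpha$ are fixed, Lemma \ref{basic} (1) gives
$u(s)\geq u(c)-CA_Y(u)$. For the other inequality, consider the partial
derivatives with respect to a fixed transcendence basis of $\C(Y)$ over
$\C(T)$. Their field of constants is $\C(T)$, because $\C(T)$ is
algebraically closed in $\C(Y)$. By the generalized Wronskian criterion
\cite[Chapter II, Section 1]{kolchin}, there are monomials
$\partial^{(1)},\dots,\partial^{(r)}$ in these derivations such that the
matrix $(\partial^{(\beta)}e_\alpha)$ is invertible. This matrix is fixed,
and
$$
\partial^{(\beta)}s=\sum_\alpha c_\alpha\,\partial^{(\beta)}e_\alpha.
$$
Solving for the $c_\alpha$ and applying Lemma \ref{basic} (1) and (3), we
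obtain $u(c_\alpha)\geq u(s)-CA_Y(u)$ for every $\alpha$.
\end{proof}

\begin{lem}\label{finite}
Let $(V,B)$ be a polyhedral Calabi--Yau pair. There are a finitely
generated subgroup $\Gamma\subset\PsAut(V,B)$, finitely many small
modifications of $V$, and finitely many base point free divisors on each
of them, with the following property. For every big movable divisor $D$
on $V$, there is $g\in\Gamma$ such that, on one of these modifications,
$g_*D$ is numerically equivalent to a non-negative rational combination
of the given divisors.
\end{lem}

\begin{proof}
By \cite{bchm}, applied to $(V,B+\varepsilon D)$, the divisor $D$ becomes
nef on a small modification. Choose representatives of the finitely many
small modifications in Definition \ref{cone} (2). On each of them choose
a cone as in Definition \ref{cone} (1). Its extremal rays are rational,
nef, and effective, so they are generated by base point free divisors.
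This proves the assertion with $\PsAut(V,B)$ in place of $\Gamma$.

The action of $\PsAut(V,B)$ on the interior of the movable cone is of
polyhedral type in the sense of \cite{looijenga}. Hence its image in
$\mathrm{GL}(N^1(V))$ is finitely generated by
\cite[Corollary 4.15]{looijenga}. We let $\Gamma$ be generated by lifts of
finitely many generators.
\end{proof}

We now transfer this information from $F$ to the total space. If
$\varphi$ is an automorphism of a function field and $u$ is a valuation,
then $u\circ\varphi$ denotes the valuation $f\mapsto u(\varphi(f))$.

\begin{prop}\label{model}
Assume that $F$ is admissible. Then there exist
\begin{itemize}
\item a finite surjective morphism $\nu:\widetilde X\to X$ from a normal
variety, and a group $\Gamma$ of automorphisms of $\C(\widetilde X)$ over
$\C(S)$,
\item a smooth projective model $Y$ of $\C(\widetilde X)$, and morphisms
$Y\overset{q}\to S_1\to S$, where $S_1$ is smooth, projective, and
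generically finite over $S$,
\item base point free divisors $L_1,\dots,L_m$ on $Y$, an effective
Cartier divisor $Z$ on $S$, and a constant $C>0$,
\end{itemize}
with the following properties.
\begin{itemize}
\item[(1)] $A_Y(u\circ\varphi)\leq CA_Y(u)$ for every $\varphi\in\Gamma$
and every valuation $u$.
\item[(2)] Let $X'$ be a small modification of $X$ over $S$, and let $D$
be an effective very ample divisor on $X'$. Then there are
$\varphi\in\Gamma$ and an effective $\Q$-divisor $G$ on $Y$, big over $S$,
such that
$$
G\equiv q^*\xi+\sum_j a_jL_j,\qquad \xi\in N^1(S_1)_\R,\quad
a_j\in\Q_{\geq0},
$$
and such that the following holds. If $N$ is a prime divisor on
$\widetilde X$ with $(\ord_N\circ\varphi)(G)>0$, then the strict transform
of $\nu(N)$ on $X'$ is a component of $D$ or of $\pi^*Z$.
\end{itemize}
\end{prop}

\begin{proof}
{\em Step 1. Choice of the data.}
Take $F^\natural=F_0\times\dots\times F_s$ as in Definition \ref{adm},
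with its product boundary $B^\natural$. Apply Lemma \ref{finite} to each
factor. The factors, the map to $F$, and the finitely many generators,
modifications, and divisors given by the lemma are all defined over a
finite extension $K'$ of $\C(S)$. From now on we regard them over $K'$.
Let $\widetilde X$ be the normalization of $X$ in $K'(F^\natural)$. By
admissibility, every horizontal prime divisor on $\widetilde X$ defines a
prime divisor on $F^\natural$.

Let $\Gamma$ be generated by the groups of Lemma \ref{finite} and by the
translations by $F_0(K')$. It acts on $\C(\widetilde X)=K'(F^\natural)$
over $K'$. By the Lang--N\'eron theorem \cite{ln}, $F_0(K')$ is finitely
generated modulo a divisible subgroup. Hence there are
$t_1,\dots,t_p\in F_0(K')$, with $p\geq1$, such that every element of
$F_0(K')\otimes\Q$ has the form
\begin{equation}\label{eq-ln}
t_0+\sum_{l=1}^p\theta_lt_l,\qquad t_0\in F_0(K'),\quad
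\theta_l\in[0,1]\cap\Q.
\end{equation}
We enlarge the list of divisors on $F_0$ by adding their pull-backs under
the translations by $pt_1,\dots,pt_p$.

Let $S_1\to S$ be a smooth projective model of $K'$. Choose a smooth
projective model $q:Y\to S_1$ of $\C(\widetilde X)$ whose generic fiber
dominates all products of the chosen modifications of the factors. Each
divisor in our lists defines a rational map from $Y$ to a projective
space. We may assume that these maps are morphisms, and we let
$L_1,\dots,L_m$ be the pull-backs of hyperplanes.

\smallskip
{\em Step 2. Proof of} (1).
For sufficiently divisible $b$, take a rational $b$-canonical form on
$F^\natural$ with divisor $-bB^\natural$. Each element of $\Gamma$
multiplies it by a root of unity, by the finiteness of log
pluricanonical representations \cite[Theorem 1.1]{fg}. Its product with a
non-zero rational $b$-canonical form on $S_1$ is a rational $b$-canonical
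form $\omega$ on $Y$ with the same property. Put
$B_Y=-\frac1b\ddiv\omega$. Then
$A_{Y,B_Y}(\ord_E)=1+\frac1b\ord_E\omega$, so $A_{Y,B_Y}$ is
$\Gamma$-invariant.

After blowing up $Y$, we may assume that $B_Y$ has simple normal crossing
support. Its horizontal coefficients are less than one, since
$(F^\natural,B^\natural)$ is klt. Choose an effective Cartier divisor $Q$
on $S$ such that $\pi^*Q$ is at least the vertical part of $B_Y$. Then
$(Y,B_Y-\pi^*Q)$ is sub-klt. Its log discrepancy
$A_{Y,B_Y}(u)+u(\pi^*Q)$ is $\Gamma$-invariant, because $u(\pi^*Q)$ depends
only on $u|_{\C(S)}$. Now (1) follows from Lemma \ref{basic} (2).

\smallskip
{\em Step 3. Vertical divisors.}
Choose $Z$ so that the following conditions hold over
$U=S\setminus\Supp Z$. The variety $U$ is smooth, $S_1\to S$ is finite and
\'etale, $q$ is smooth, and $\Supp B_Y$ is a relative simple normal
crossing divisor. Moreover, every vertical prime divisor on
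$\widetilde X$ whose image meets $U$ appears on $Y$. Since $q$ has
connected fibers, such a divisor $N$ coincides over $U$ with $q^*P$ for a
prime divisor $P$ on $S_1$. We claim that
\begin{equation}\label{eq-fixed}
\ord_N\circ\varphi=\ord_N\qquad\text{for every }\varphi\in\Gamma.
\end{equation}
Indeed, $u=\ord_N\circ\varphi$ restricts to $\ord_P$ on $K'$, and
$A_{Y,B_Y}(u)=A_{Y,B_Y}(\ord_N)=1$. Hence $A_{Y,B_Y+q^*P}(u)=0$. Over the
generic point of $P$, the pair $(Y,B_Y+q^*P)$ is log smooth, and all its
coefficients other than that of $N$ are less than one. Thus $u$ is a
multiple of $\ord_N$, and \eqref{eq-fixed} follows.

\smallskip
{\em Step 4. Proof of} (2).
Put $D^\natural=\sum_E\ord_E(D)E$, where $E$ runs over the prime divisors
on $F^\natural$. The members of $|D|$ give in this way a linear system
without fixed components which defines a generically finite map. So
$D^\natural$ is big and movable. Over $\overline{K'}$, it is linearly
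equivalent to a sum of pull-backs of divisors on the factors. This can be
checked on a product of resolutions, in which at most one factor has
positive irregularity. The divisors on the factors are big and movable by
the K\"unneth formula.

Apply Lemma \ref{finite} to them. Numerical and $\Q$-linear equivalence
agree on $F_l$ for $l\geq1$. On $F_0$, we obtain a class $\Lambda+\alpha$,
where $\Lambda$ is an ample non-negative rational combination of the
divisors in the original list and $\alpha$ is numerically trivial. The
class $\alpha$ is Galois invariant, so it lies in
$\Pic^0_{F_0}(K')\otimes\Q$. Since $\Lambda$ is ample, the homomorphism
$t\mapsto t^*\Lambda-\Lambda$ induces an isomorphism
$$
F_0(K')\otimes\Q\longrightarrow\Pic^0_{F_0}(K')\otimes\Q.
$$
Write the preimage of $\alpha$ in the form \eqref{eq-ln}. By the theorem
of the square,
$$
(-t_0)^*(\Lambda+\alpha)\sim_\Q
\Bigl(1-\sum_l\frac{\theta_l}{p}\Bigr)\Lambda
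+\sum_l\frac{\theta_l}{p}\,(pt_l)^*\Lambda.
$$

We have found $g\in\Gamma$ such that, on a product of the chosen
modifications, $g_*D^\natural$ is $\Q$-linearly equivalent to a
non-negative rational combination of the divisors in our lists. Both
sides are defined over $K'$, so the equivalence holds over $K'$. Let
$G_\eta$ be the pull-back of $g_*D^\natural$ from this product to the
generic fiber of $q$. It is effective and big. It is the restriction of
$$
G^0=\tfrac1k\ddiv f+\sum_j a_jL_j
$$
for some $f\in\C(Y)$, some integer $k>0$, and some $a_j\in\Q_{\geq0}$.
Over $U$, the vertical part of $G^0$ is a pull-back from $S_1$. Subtract
this pull-back, and then add a large multiple of $\pi^*Z$. The result is
an effective $\Q$-divisor $G\equiv q^*\xi+\sum a_jL_j$ which extends
$G_\eta$ and has no vertical component over $U$.

Let $\varphi=g^*$. If $N$ is horizontal, then
$$
(\ord_N\circ\varphi)(G)=\operatorname{mult}_{g(N)}(g_*D^\natural)
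=\operatorname{mult}_N(D^\natural)=\ord_N(D).
$$
If $N$ is vertical and its image meets $U$, then
$(\ord_N\circ\varphi)(G)=\ord_N(G)=0$ by \eqref{eq-fixed}. Every other $N$
lies over $\Supp Z$. This proves (2).
\end{proof}

We can now prove the estimate.

\begin{proof}[Proof of Theorem \ref{volume}]
We use the data of Proposition \ref{model}. Let
$\rho_j:Y\to\mathbb P^{N_j}$ be the morphism defined by $L_j$. For
$J\subset\{1,\dots,m\}$, let $T_J$ be a projective resolution of the Stein
factorization of
$$
\bigl(q,(\rho_j)_{j\in J}\bigr):Y\longrightarrow
S_1\times\prod_{j\in J}\mathbb P^{N_j}.
$$
The conclusions of Proposition \ref{model} remain true on any higher
smooth model of $Y$, by Lemma \ref{basic} (2) and by pulling back $G$. So
we may assume that all the maps $\rho_J:Y\to T_J$ are morphisms. They have
connected fibers. Fix effective very ample divisors $H$ on $Y$ and $H_S$
on $S$, where $H_S=0$ if $S$ is a point. Then
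\begin{equation}\label{eq-big}
\pi^*H_S+\sum_{j\in J}L_j\sim\rho_J^*H_J
\end{equation}
for a big divisor $H_J$ on $T_J$.

Let $X'$ and $x$ be as in the theorem, and let $v$ be a valuation with
center $x$, normalized by $A_{X',\Delta'}(v)=1$. We must bound $\vol(v)$
from below. In what follows, $C$ denotes positive constants which do not
depend on $X'$, $x$, or $v$. It may change from line to line.

Choose an effective very ample divisor $D$ on $X'$ with $x\notin\Supp D$,
and take $\varphi$, $G$, and the $a_j$ as in Proposition \ref{model} (2).
Put $e=\deg\nu$. Let $w_1,\dots,w_e$ be the extensions of $v$ to
$\C(\widetilde X)$, each repeated according to its local degree. Thus
$$
v(\Nm f)=\sum_{i=1}^e w_i(f)\qquad(f\in\C(\widetilde X)^*).
$$
We identify Weil divisors on $X$ and on $X'$. For a prime divisor $N$ on
$\widetilde X$, we put
$$
v_i=w_i\circ\varphi,\qquad u_N=\ord_N\circ\varphi,\qquad
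\lambda_N=v(\nu_*N)\geq0.
$$
Here $\lambda_N$ is computed on the $\Q$-factorial variety $X'$.

Let $\mathcal N$ be the finite set of components of $\pi^*Z$ on
$\widetilde X$. By assumption, $A_{X,\Delta}(v)\leq1$. So Lemma
\ref{basic} (2) and Proposition \ref{model} (1) give the first two of the
following inequalities:
\begin{equation}\label{eq-bounds}
A_Y(v_i)\leq C,\qquad A_Y(u_N)\leq C,\qquad\lambda_N\leq C
\qquad(N\in\mathcal N).
\end{equation}
The third one holds because
$\lambda_N\leq e\,v(\pi^*Z)=e\,v_1(\pi^*Z)\leq C$, by Lemma \ref{basic} (1).

For a $\Q$-divisor $E$ on $Y$, we define
$$
\gamma(E)=\sum_Nu_N(E)\lambda_N-\sum_{i=1}^ev_i(E),
$$
where $N$ runs over all prime divisors on $\widetilde X$. The first sum is
finite.

\begin{cla}\label{cla1}
The function $\gamma$ defines a linear form on $N^1(Y)_\R$. We have
$\gamma(\pi^*H_S)=0$, and $\gamma(E)\geq-C\,E\cdot H^{n-1}$ for every
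pseudo-effective class $E$.
\end{cla}

\begin{proof}[Proof of Claim \ref{cla1}]
If $E=\ddiv f$, then the first sum is
$$
v(\nu_*\ddiv\varphi(f))=v(\Nm\varphi(f))=\sum_iv_i(f).
$$
So $\gamma$ respects $\Q$-linear equivalence. If $E$ is effective, then
the first sum is non-negative, and the stated inequality follows from
\eqref{eq-bounds} and Lemma \ref{basic} (1).

Let $E\equiv0$. For every $k\in\mathbb Z$, the divisor $H+kE$ is ample, so
$\gamma(H)+k\gamma(E)\geq-CH^n$. Hence $\gamma(E)=0$. Thus $\gamma$ is a
linear form on $N^1(Y)_\R$, and the inequality extends to
pseudo-effective classes by continuity.

Finally, we may move $H_S$ so that it does not contain $\pi(x)$. Since
$\varphi$ fixes $\C(S)$, both sums for $E=\pi^*H_S$ are then zero.
\end{proof}

\begin{cla}\label{cla2}
Let $J\subset\{1,\dots,m\}$, and assume that $\gamma(L_j)\leq C$ for every
$j\in J$. Then $|\gamma(\rho_J^*\zeta)|\leq C\|\zeta\|$ for every
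$\zeta\in N^1(T_J)_\R$, where $\|\cdot\|$ is a fixed norm.
\end{cla}

\begin{proof}[Proof of Claim \ref{cla2}]
By \eqref{eq-big} and Claim \ref{cla1}, $\gamma(\rho_J^*H_J)\leq C$. There
is a fixed $\delta>0$ such that $H_J\pm\zeta$ are big whenever
$\|\zeta\|\leq\delta$. We apply Claim \ref{cla1} to their pull-backs.
\end{proof}

The coefficients $a_j$ may have very different orders of magnitude. The
next claim treats them one at a time.

\begin{cla}\label{cla3}
We have $\gamma(H)\leq C$.
\end{cla}

\begin{proof}[Proof of Claim \ref{cla3}]
Renumber the $L_j$ so that $a_1\geq\dots\geq a_r>0$ and $a_j=0$ for $j>r$.
There are only finitely many numberings. We show by induction on $k$ that
$\gamma(L_k)\leq C$ for $1\leq k\leq r$.

Assume this for the indices in $J=\{1,\dots,k-1\}$. For some
$\xi'\in N^1(T_J)_\R$, we have
$$
\frac1{a_k}G\equiv\rho_J^*\xi'+L_k+\sum_{j>k}\frac{a_j}{a_k}L_j,
\qquad 0\leq\frac{a_j}{a_k}\leq1.
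$$
We apply Lemma \ref{descent} to $\rho_J$ and $G/a_k$, with
$\mathcal B=\sum_j[0,1]\cdot[L_j]$ and
$$
\mathcal U=\{v_1,\dots,v_e\}\cup\{u_N\mid N\in\mathcal N\}.
$$
It gives an effective divisor $G_T$ on $T_J$. Put $E=G/a_k-\rho_J^*G_T$.
By \eqref{eq-bounds}, $|u(E)|\leq C$ for every $u\in\mathcal U$. Moreover,
\begin{equation}\label{eq-E}
E\equiv\rho_J^*\zeta+L_k+\sum_{j>k}\frac{a_j}{a_k}L_j,
\qquad\|\zeta\|\leq C.
\end{equation}

Let us estimate $\gamma(E)$. The terms $v_i(E)$, and the terms
$u_N(E)\lambda_N$ with $N\in\mathcal N$, are bounded by \eqref{eq-bounds}.
Let $N\notin\mathcal N$. If $\nu(N)$ is a component of $D$, then
$\lambda_N=0$, because $x\notin\Supp D$. Otherwise $u_N(G)=0$ by
Proposition \ref{model} (2), and then $u_N(E)\leq0$ because $G_T$ is
effective. We conclude that $\gamma(E)\leq C$.

By Claim \ref{cla2}, $\gamma(\rho_J^*\zeta)\geq-C$. By Claim \ref{cla1},
$\gamma(L_j)\geq-C$ for every $j$. Therefore, \eqref{eq-E} implies
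$\gamma(L_k)\leq C$. This completes the induction.

Now let $J=\{1,\dots,r\}$. Since $G$ is big over $S$, the morphism
$\rho_J$ is birational, and $\rho_J^*H_J$ is big on $Y$. Hence
$\rho_J^*H_J-\delta H$ is big for a fixed $\delta>0$. We have
$\gamma(\rho_J^*H_J)\leq C$ by \eqref{eq-big}, so Claim \ref{cla1} gives
$\gamma(H)\leq C$.
\end{proof}

It remains to count functions near $x$. Consider the effective divisor
$$
P=\sum_Nu_N(H)\,\nu_*N
$$
on $X'$. By Claim \ref{cla3}, \eqref{eq-bounds}, and Lemma \ref{basic} (1),
$$
v(P)=\gamma(H)+\sum_iv_i(H)\leq C.
$$
Let $\mathcal O=\mathcal O_{X',x}$, and let $\widetilde{\mathcal O}$ be its
integral closure in $\C(\widetilde X)$. Take $k>0$ such that $kP$ is
Cartier, and let $h$ be a local equation of $kP$ at $x$. Let
$0\ne f\in H^0(Y,\mathcal O_Y(kH))\subset\C(Y)$. For every $N$,
$$
\ord_N(\varphi(f))=u_N(f)\geq-k\,u_N(H)\geq-k\ord_N(P).
$$
Hence $h\varphi(f)\in\widetilde{\mathcal O}$. By Lemma \ref{basic} (1),
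$$
w_1(h\varphi(f))=k\,v(P)+v_1(f)\leq k\,v(P)+v_1(\ddiv f+kH)\leq C_0k,
$$
where $C_0$ does not depend on $X'$, $x$, $v$, $k$, or $f$. Every element
of $\mathfrak a_{>C_0k}(v)\widetilde{\mathcal O}$ has $w_1$-value greater
than $C_0k$. Therefore, $f\mapsto h\varphi(f)$ induces an injective linear
map
$$
H^0(Y,\mathcal O_Y(kH))\longrightarrow
\widetilde{\mathcal O}/\mathfrak a_{>C_0k}(v)\widetilde{\mathcal O}.
$$

The finite $\mathcal O$-module $\widetilde{\mathcal O}$ contains
$\mathcal O^{\oplus e}$ with a quotient of dimension less than $n$. The
ideal $\mathfrak a_{>C_0k}(v)$ contains a power of the maximal ideal whose
exponent is $O(k)$. So, for fixed $v$ and $k\to\infty$,
$$
h^0(Y,\mathcal O_Y(kH))\leq
e\length\bigl(\mathcal O/\mathfrak a_{>C_0k}(v)\bigr)+O(k^{n-1}).
$$
It follows that $\vol(v)\geq H^n/(eC_0^n)$. Since $A_{X',\Delta'}(v)=1$,
the theorem holds with $\varepsilon=H^n/(eC_0^n)$.
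\end{proof}

\begin{thm}[Termination for admissible fibers]\label{general}
If $F$ is admissible, then every $(K_X+\Delta)$-minimal model program over
$S$ terminates.
\end{thm}

\begin{proof}
There are only finitely many divisorial contractions, and the geometric
generic fiber remains admissible after each birational step. So we may
assume that the program consists of flips
$(X_i,\Delta_i)\dashrightarrow(X_{i+1},\Delta_{i+1})$ with $X_0=X$. Then
$A_{X_i,\Delta_i}\geq A_{X,\Delta}$ for every $i$. By Theorems
\ref{volume} and \ref{index}, there is $r>0$ such that
$r(K_{X_i}+\Delta_i)$ is Cartier for every $i$. We conclude by Lemma
\ref{shok}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{general}, it suffices to check that $F$ is admissible. Let
$(F,B)$ be a Calabi--Yau pair. In case (iii), a small $\Q$-factorialization
of $F$ serves as $F^\natural$, by Theorem \ref{known} (3).

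In cases (i) and (ii), let $(F',B')\to(F,B)$ be a crepant terminal model
(see \cite{bchm}). We apply Theorem \ref{decomp} to $(F',B')$, and we let
$F^\natural$ be the product of small $\Q$-factorializations of the factors.
It maps onto $F$ by a generically finite morphism, so the condition on
divisors in Definition \ref{adm} is satisfied. In case (i), all the
factors have dimension at most two. In case (ii), we have $B'\ne0$,
because a terminal variety with torsion canonical divisor is not
uniruled. Hence $1\leq\dim R\leq3$, and the other factors have dimension
at most two. In both cases the factors are polyhedral by Theorem
\ref{known}.
\end{proof}

\section{Irregular varieties and pairs of Calabi--Yau type}\label{sec4}

We turn to minimal model programs without a prescribed base.

\begin{proof}[Proof of Theorem \ref{irregular}]
Since $X$ has rational singularities, the Albanese map of a resolution
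descends to a morphism on $X$. The variety $S$ is finite over the Albanese
variety, so it contains no rational curves. By the cone theorem, every
$(K_X+\Delta)$-negative extremal ray is generated by a rational curve. Its
contraction, and its flip if the contraction is small, are therefore
defined over $S$. By induction, every $(K_X+\Delta)$-minimal model program
is a program over $S$. It terminates by Theorem \ref{main}.
\end{proof}

\begin{ex}
Let $X$ be a smooth projective variety of any dimension whose Albanese
fibration has a relatively minimal rational elliptic surface $F$ with a
section as its geometric generic fiber. Half the sum of two smooth
elliptic fibers is a klt Calabi--Yau boundary on $F$. So every
$(K_X+\Delta)$-minimal model program terminates, for every klt boundary
$\Delta$. Here $K_X$ is not pseudo-effective, and $F$ may have infinitely
many $(-1)$-curves. This case uses neither \cite{xu} nor \cite{oai-ab}.
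\end{ex}

In Theorem \ref{cytype}, the variety $X$ may have a factor with trivial
canonical class for which the cone conjecture is unknown. Such a factor
does not affect the Cartier index of $K_X+\Delta$.

\begin{proof}[Proof of Theorem \ref{cytype}]
The hypothesis is preserved by each birational step of the program, so we
may assume that there are only flips. By Lemma \ref{shok}, it is enough to
bound the Cartier index of $K_{X'}+\Delta'$ on all small modifications
$X'$ of $X$.

By Theorem \ref{decomp}, there is a finite cover $\nu:R\times V\to X$,
\'etale in codimension one, such that $R$ is rationally connected,
$K_V\sim_\Q0$, and $\nu^*B=\mathrm{pr}_1^*B_R$. Since $0\leq\Delta\leq B$,
we have $\nu^*\Delta=\mathrm{pr}_1^*\Delta_R$ for some $\Delta_R$. Fix
small $\Q$-factorializations $R_0$ and $V_0$ of $R$ and $V$.

By Theorem \ref{known} (3), the small modifications of $R_0$ fall into
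finitely many isomorphism classes. Each of them is $\Q$-factorial and has
a finitely generated class group. So there is $r>0$ such that $r\Delta$ is
integral, $rK_{V_0}\sim0$, and $r(K_{R'}+\Delta_{R'})$ is Cartier on every
small modification $R'$ of $R_0$.

Let $\nu':\widetilde X'\to X'$ be the normalization of $X'$ in
$\C(R\times V)$. It is isomorphic to $R_0\times V_0$ in codimension one.
Since $R_0$ has irregularity zero, an ample divisor on $\widetilde X'$
corresponds to a class $\mathrm{pr}_1^*D_1+\mathrm{pr}_2^*D_2$, where $D_1$
and $D_2$ are big and movable. By \cite{bchm}, they become semi-ample on
small modifications $R'$ and $V'$. This gives a small birational morphism
$\mu:R'\times V'\to\widetilde X'$.

The divisor
$$
r\mu^*\nu'^*(K_{X'}+\Delta')\sim
r\,\mathrm{pr}_1^*(K_{R'}+\Delta_{R'})
$$
is Cartier and numerically trivial over $\widetilde X'$. We apply the
relative base point free theorem \cite[Theorem 3.24]{km} to the
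Calabi--Yau pair $(R'\times V',\mathrm{pr}_1^*B_{R'})$. It shows that all
large multiples of this divisor, and hence the divisor itself, are
pull-backs of Cartier divisors. Thus $r\nu'^*(K_{X'}+\Delta')$ is Cartier.
Taking the norm, we see that $r\deg\nu\cdot(K_{X'}+\Delta')$ is Cartier.
\end{proof}

\subsection{Appendix}
We add two remarks on the hypotheses.

First, the proof of Theorem \ref{cytype} uses only $(\mathrm G_{\dim R})$,
where $R$ is the rationally connected factor. Thus it does not need
\cite{oai-ab} when $\dim R\leq3$, whatever the dimension of $X$.

Second, by Theorems \ref{decomp} and \ref{general}, the cone conjecture in
dimension at most $d$, together with $(\mathrm G_d)$, implies the
conclusion of Theorem \ref{main} for every $d$-dimensional fiber of
Calabi--Yau type. Our argument does not treat a fiber such as the blow-up
of $\mathbb P^2$ at ten very general points. Its nef cone is not
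polyhedral and its automorphism group is trivial, so there is no analogue
of Lemma \ref{finite}.

\end{document}
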